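\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{conjecture}[thm]{Conjecture}
\newtheorem{ques}[thm]{Question}
\newtheorem*{thmA}{Theorem \ref{thm:flat}}
\newtheorem*{thmB}{Theorem \ref{thm:transfer}}
\newtheorem*{thmC}{Theorem \ref{thm:hyp}}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\Hom}{\mathrm{Hom}}

\title[Counterexamples to the asymptotic expansion conjecture]
{Hyperbolic counterexamples to the asymptotic expansion conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}

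\begin{document}

\begin{abstract}
We disprove the asymptotic expansion conjecture for the $SU(2)$
Witten--Reshetikhin--Turaev invariants, in its standard form. The invariants of the flat
Hantzsche--Wendt manifold grow like $\sqrt r\log r$, and a Dehn surgery construction transfers
the growth of any closed $3$-manifold to hyperbolic ones. For every $j\geq 1$ we obtain
infinitely many hyperbolic rational homology spheres whose invariants grow like a power of $r$
times $(\log r)^j$.
\end{abstract}

\maketitle

\section{Introduction}

The $SU(2)$ Witten--Reshetikhin--Turaev invariants of a closed oriented $3$-manifold $M$ form a
sequence of complex numbers $Z_r(M)$, indexed by the integers $r\geq3$, where $r-2$ is the level
\cite{Witten,RT}. We normalize them by $Z_r(S^1\times S^2)=1$. Then $|Z_r(M)|^2$ is the
Turaev--Viro invariant $TV_r(M)$ at the root $q=e^{\pi i/r}$. At this root the theory is
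unitary, and the sequence is bounded by a polynomial in $r$.

Witten's path integral predicts that the large $r$ behavior of $Z_r(M)$ is governed by the flat
$SU(2)$ connections on $M$; see \cite{Witten,FreedGompf}. Andersen turned this prediction into
the following statement about all closed $3$-manifolds \cite{Andersen},
\cite[Section 7]{Problems}.

\begin{conjecture}[Asymptotic Expansion Conjecture]\label{conj:AEC}
Let $M$ be a closed oriented $3$-manifold, and let $s_1,\dots,s_t\in\R/\Z$ be the distinct
Chern--Simons invariants of its flat $SU(2)$ connections. Then there is an asymptotic expansion
\[
Z_r(M)\ \sim\ \sum_{\nu=1}^t e^{2\pi i r s_\nu}\,P_\nu(r)\qquad (r\to\infty),
\]
where each $P_\nu$ is a formal series in rational powers of $r$ that decrease to $-\infty$.
\end{conjecture}

Published versions differ in the exponents that they allow and in their framing conventions. Our
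results contradict the statement above for any real exponents, any finite set of phases and any
framing.

The conjecture has been verified for lens spaces and torus bundles \cite{Jeffrey}, for large
classes of Seifert manifolds \cite{Rozansky,Hansen2}, and for mapping tori of finite order
\cite{Andersen}. A complete proof for Seifert fibered homology spheres was given recently by
Andersen, Han, Li, Misteg{\aa}rd, Sauzin and Sun \cite{AHLMSS}. Among hyperbolic manifolds,
Charles and March\'e established the leading term for most surgeries on the figure-eight knot
\cite{CharlesMarche}. Logarithms are permitted in the expansions that Andersen and Petersen obtain
for certain mapping tori \cite{AP}, and in Garoufalidis's conjectures on analytic continuation
\cite{Garoufalidis}. We know of no closed $3$-manifold for which they had been shown to occur.

Our aim is to show that Conjecture \ref{conj:AEC} is false, and that it remains false for
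hyperbolic rational homology spheres. The idea of transferring growth by Dehn surgery comes from work of Kalfagianni and Melby
\cite{KM} on a different problem, the exponential growth of Turaev--Viro invariants at
$q=e^{2\pi i/r}$. They begin with a closed manifold whose growth is known and use twisting
operations to exhibit it as a Dehn filling of hyperbolic knot exteriors. An inequality of
Detcherry and Kalfagianni \cite{DK} then carries the growth from the filling to the exterior.
Shared surgeries have since been applied to skein modules as well \cite{Kalf26}. Here we construct knots for which the inequality is an equality up to a constant, so
that the growth passes on from the exterior to other fillings.

\subsection{Main results}
We write $f_r\asymp g_r$ if $f_r/g_r$ lies between two positive constants for all large $r$.

Let $Y_0$ be the manifold obtained by surgery on the following link. Take a Hopf link with both
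framings $0$, and add two meridians to each component, with framings $2$ and $-2$. This is the
Hantzsche--Wendt manifold, the flat rational homology sphere.

\begin{thm}\label{thm:flat}
For all $r\geq3$ we have
\[
Z_r(Y_0)=(-1)^r\sqrt{\frac2r}\sum_{\substack{0<j<r\\ j\ \mathrm{odd}}}\cot\frac{\pi j}{2r}
=(-1)^r\,\frac{\sqrt{2r}}{\pi}\,\log r+O(\sqrt r).
\]
\end{thm}

The first equality is elementary, and it could also be extracted from Hansen's formula for
Seifert manifolds \cite{Hansen1}. The manifold $Y_0$ fibers over the projective plane, and
non-orientable bases of odd genus are not covered by the asymptotic theorem of \cite{Hansen2}.

Our main construction shows that the growth of every $3$-manifold occurs among hyperbolic ones.
Let $L$ be the lens space given by $3$-surgery on the unknot.

\begin{thm}\label{thm:transfer}
Let $Y$ be a closed, connected, oriented $3$-manifold and let $N\geq1$. There are an integer
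$m\geq1$ and a hyperbolic knot $K$ in $X=Y\#(\#^{2m}L)$ with infinitely many distinct integral
surgeries $M$ satisfying the following:
\begin{enumerate}[(a)]
\item The manifold $M$ is hyperbolic and $b_1(M)=b_1(Y)$.
\item We have
\[
Z_r(M)=\Phi_r\cdot\big(Z_r(Y)+O(r^{-N})\big),\qquad\text{where}\quad |\Phi_r|\asymp r^{2m-3/2}.
\]
\end{enumerate}
\end{thm}

Combining the two theorems, we obtain:

\begin{thm}\label{thm:hyp}
For every $j\geq1$ there are an integer $d$ and infinitely many closed hyperbolic rational
homology spheres $M$ such that:
\begin{enumerate}[(a)]
\item We have $|Z_r(M)|\asymp r^{d}(\log r)^j$.
\item Conjecture \ref{conj:AEC} fails for $M$.
\end{enumerate}
\end{thm}

The proof of Theorem \ref{thm:transfer} runs as follows. Write $Z_r(X,K;a)$ for the invariant of
$X$ containing $K$ with color $a$. The Turaev--Viro invariant of the exterior of $K$ is
$\sum_a|Z_r(X,K;a)|^2$, and the term $a=0$ equals $TV_r(X)$. This is the filling inequality at
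our root. We thread $K$ through the lens space summands, two strands at a time, so that each pair
of summands damps all colors other than $0$ and $r-2$. To be hyperbolic, $K$ must also be knotted
through $Y$. We arrange this with a long commutator of twists, which the small colors hardly
detect. The surgery formula for $M$ is then dominated by the colors $0$ and $r-2$, and these see
only $X$.

The use of braid commutators to hide knotting from finite type invariants goes back to Stanford
\cite{Stanford}, and it was combined with hyperbolic geometry in \cite{Kalf04}. The idea of
imitating a given manifold by hyperbolic ones is due to Kawauchi \cite{Kawauchi}.

Our results do not contradict Witten's formula for manifolds whose flat connections are all
non-degenerate. They also leave open the weaker conjecture in which powers of $\log r$ are
allowed. Theorem \ref{thm:hyp} shows that such a conjecture has to allow arbitrarily high powers.

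\subsection{Organization}
Section \ref{sec:flat} fixes conventions and proves Theorem \ref{thm:flat}. The knots $K$ are
built in Section \ref{sec:knots}. In Section \ref{sec:transfer} we estimate their colored
invariants and prove Theorem \ref{thm:transfer}. Section \ref{sec:AEC} contains the proof of
Theorem \ref{thm:hyp} and two questions.

\section{A flat manifold with logarithmic growth}\label{sec:flat}

In this section we recall the surgery formula and evaluate two Gauss sums. One of them gives
Theorem \ref{thm:flat}, and the other is needed in Section \ref{sec:transfer}.

We work in the modular category of $SU(2)$ at level $r-2$; see \cite{Turaev}. Its simple objects
$V_a$ are indexed by the \emph{colors} $a=0,\dots,r-2$. Put
\[
S_{ab}=\sqrt{\frac2r}\,\sin\frac{\pi(a+1)(b+1)}{r},\qquad
d_a=\frac{S_{0a}}{S_{00}},\qquad
\theta_a=e^{\pi i a(a+2)/2r}.
\]
The matrix $S$ is symmetric and $S^2=1$. We have $\D:=S_{00}^{-1}\asymp r^{3/2}$, and
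$\kappa:=\sum_aS_{0a}d_a\theta_a$ has modulus one. With $\tilde a:=\min(a,r-2-a)$,
\begin{equation}\label{eq:dim}
\tfrac2\pi(\tilde a+1)\leq d_a\leq \tilde a+1 .
\end{equation}

A colored ribbon graph $\Gamma\subset S^3$ has an evaluation $\langle\Gamma\rangle\in\C$. A full
twist of a band of total color $b$ acts by $\theta_b$. A $0$-framed circle of color $x$ around
such a band acts by $S_{xb}/S_{0b}$. If $M$ is surgery on a framed link $J$ whose linking matrix
has signature $\sigma$, and $\Gamma$ is disjoint from $J$, then
\begin{equation}\label{eq:RT}
Z_r(M,\Gamma)=\kappa^{-\sigma}\D^{-1}\sum_{\mathbf a}\Big(\prod_iS_{0a_i}\Big)
\langle J_{\mathbf a}\cup\Gamma\rangle ,
\end{equation}
where $\mathbf a$ runs over the colorings of $J$. In particular,
\begin{equation}\label{eq:sum}
Z_r(M\#M')=\D\,Z_r(M)\,Z_r(M').
\end{equation}
If $K\subset X$ is a framed knot and $X_K(p)$ is surgery along its framing plus $p$ meridians,
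then for some $\sigma\in\{0,\pm1\}$ independent of $r$,
\begin{equation}\label{eq:surgery}
Z_r(X_K(p))=\kappa^{-\sigma}\D^{-1}\sum_a d_a\,\theta_a^p\,Z_r(X,K;a).
\end{equation}

For an integer $f$, set $g_f(a):=\sum_xS_{0x}\theta_x^fS_{xa}$. We will need the following lemma.

\begin{lem}\label{lem:gauss}
Let $a$ be a color and let $t=a+1$.
\begin{enumerate}[(a)]
\item If $t+r$ is even, then $g_2(a)=0$. Otherwise $|g_2(a)|=\frac{2}{\sqrt r}\sin\frac{\pi t}{2r}$.
\item We have $|g_3(0)|\asymp r^{-1/2}$. For all large $r$ and all $a$, we have
$|g_3(a)|\leq\frac65|g_3(0)|$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $f>0$. As a function of $y=x+1$, the summand of $g_f(a)$ is even, has period $2r$, and
vanishes at $y=0$ and $y=r$. Hence
\[
|g_f(a)|=\frac1{2r}\,|G(t-1)-G(t+1)|,\qquad G(u)=\sum_{y\bmod 2r}e^{\pi i(fy^2+2uy)/2r}.
\]
Reciprocity for Gauss sums \cite[Theorem 1.2.2]{BEW} gives
\[
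G(u)=\sqrt{\frac{2r}f}\;e^{\pi i/4}\,e^{-\pi iu^2/2rf}\,E_f(u),\qquad
E_f(u)=\sum_{z\bmod f}e^{-2\pi i(rz^2+uz)/f}.
\]
Therefore
\begin{equation}\label{eq:gf}
|g_f(a)|=\frac{1}{\sqrt{2rf}}\,\big|E_f(t-1)-e^{-2\pi it/rf}E_f(t+1)\big| .
\end{equation}
Since $E_2(u)=1+(-1)^{r+u}$, part (a) follows.

Let $\zeta=e^{-2\pi ir/3}$. Then $E_3(u)$ equals $1+2\zeta$ if $3$ divides $u$, and $1-\zeta$
otherwise. For $t=1$ the absolute value in \eqref{eq:gf} is $3+O(1/r)$. For any $t$ it is at most
$3$ when $\zeta=1$, and at most $2\sqrt3$ when $\zeta\neq1$. As $2\sqrt3/3<6/5$, this proves (b).
\end{proof}

\begin{thmA}
For all $r\geq3$ we have
\[
Z_r(Y_0)=(-1)^r\sqrt{\frac2r}\sum_{\substack{0<j<r\\ j\ \mathrm{odd}}}\cot\frac{\pi j}{2r}
=(-1)^r\,\frac{\sqrt{2r}}{\pi}\,\log r+O(\sqrt r).
\]
\end{thmA}

\begin{proof}
Clearing the rows and columns of the four meridians turns the linking matrix into
$\mathrm{diag}(2,-2,2,-2)\oplus\left(\begin{smallmatrix}0&1\\1&0\end{smallmatrix}\right)$. So
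its signature is $0$, and $Y_0$ is a rational homology sphere.

The Hopf link colored by $a,b$ evaluates to $\D S_{ab}$. Summing over the colors of the two
meridians of the first component gives the factor $g_2(a)g_{-2}(a)/S_{0a}^2$, and likewise for the
second. Since $g_{-2}=\overline{g_2}$, formula \eqref{eq:RT} becomes
\[
Z_r(Y_0)=\sum_{a,b}u_aS_{ab}u_b,\qquad u_a=\frac{|g_2(a)|^2}{S_{0a}} .
\]
By Lemma \ref{lem:gauss}(a), with $t=a+1$, we have $u_a=\sqrt{2/r}\,\tan(\pi t/2r)$ if $t+r$ is
odd, and $u_a=0$ otherwise.

For $0<j<r$, the sum $\sum_{y=1}^{r-1}\sin(\pi jy/r)$ equals $\cot(\pi j/2r)$ if $j$ is odd and
vanishes if $j$ is even. Taking $j=r-t$, we find that $u=Sv$, where $v_b=(-1)^b$. Thus $Su=v$ and
$Z_r(Y_0)=\sum_a(-1)^au_a$. All non-zero terms have $a\equiv r \pmod 2$, which gives the first
equality. The second follows because $\cot x=1/x+O(1)$ on $(0,\pi/2]$ and the reciprocals of the
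odd numbers below $r$ sum to $\frac12\log r+O(1)$.
\end{proof}

\begin{remark}
Here is a heuristic explanation, which is not used in any proof. At the flat connection given by
the holonomy of the flat metric on $Y_0$, the Chern--Simons functional has three null directions,
and its cubic term on them is $xyz$. The corresponding integral $r^{3/2}\int e^{irxyz}$ over a
neighborhood of the origin has order $\sqrt r\log r$.
\end{remark}

\section{Hyperbolic knots from twisting}\label{sec:knots}

In this section we construct the knots of Theorem \ref{thm:transfer}. They are obtained from an
unknot in $Y$ by twisting along circles, as in the Rolfsen twists used in \cite{KM}.

\subsection{Chains of circles}
The \emph{standard tangle} $(B,\beta)$ is a $3$-ball with two nested planar cups, framed by the
plane. Near $\partial B$, the ball is foliated by concentric \emph{level spheres}, each meeting
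$\beta$ in four points, numbered $1,2,3,4$ from left to right. One cup runs from $4$ to $1$ and
the other from $2$ to $3$. On a level sphere, let $\gamma$ be the round circle enclosing the
points $1,2$, and let $\delta$ be the one enclosing $2,3$. By \emph{twisting along} one of these
circles we mean inserting full twists into the two framed strands that it encloses.

\begin{definition}
A \emph{chain of length $l$} in $B$ consists of circles $C_1,\dots,C_l$ lying on level spheres
$\Sigma_1,\dots,\Sigma_l=\partial B$, listed from the inside out. The circle $C_i$ is $\gamma$ for
odd $i$ and $\delta$ for even $i$.
\end{definition}

Embed $B$ in $Y$. In a collar outside $B$, close up $\beta$ by two planar caps, joining $1$ to $2$
and $3$ to $4$. The result is an oriented, $0$-framed unknot $U\subset Y$.

A compact orientable $3$-manifold with non-empty boundary, other than a ball, is called
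\emph{excellent} if it is irreducible, $\partial$-irreducible, atoroidal and anannular. We use the
following results of Myers and Thurston.

\begin{thm}[{\cite[Theorem 1.1]{Myers}, \cite{Morgan}}]\label{thm:myers}
\leavevmode
\begin{enumerate}[(a)]
\item In a compact, connected, orientable $3$-manifold without sphere boundary components, every
properly embedded arc is homotopic, relative to its endpoints, to an arc with excellent exterior.
\item Let $E$ be excellent, with connected boundary of genus at least two, and let $P$ be a pants
decomposition of $\partial E$. Then $E\setminus P$ has a complete hyperbolic metric of finite
volume with totally geodesic boundary.
\end{enumerate}
\end{thm}

Part (b) is the hyperbolization theorem for pared manifolds, in the case where the boundary
consists of thrice-punctured spheres.

Apply part (a) to the exterior of the two caps in $Y\setminus\mathrm{int}\,B$, and to an arc
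joining the annuli around the two caps. Extend the resulting arc so that it ends on $U$, and let
$B'$ be a regular neighborhood of it. Then $U\cap B'$ is a trivial tangle with two strands, and we
identify $(B',U\cap B')$ with the standard tangle, respecting orientations and framings. The
exterior $E$ of $U$ in $Y\setminus\mathrm{int}(B\cup B')$ is excellent. The ball $B'$ depends only
on $Y$, and it is fixed from now on.

\begin{prop}\label{prop:link}
Let $m,l\geq1$. The link $\mathcal L\subset Y$ consisting of $U$, a chain $C_1,\dots,C_{2m}$ in
$B$, and a chain $C'_1,\dots,C'_l$ in $B'$ is hyperbolic.
\end{prop}

\begin{proof}
Each level sphere carrying one of the circles meets $Y\setminus\mathcal L$ in two
thrice-punctured spheres. Cutting along all of these leaves three kinds of pieces.
\begin{enumerate}[(i)]
\item The piece outside $B\cup B'$ is $E\setminus P$, where $P$ consists of $C_{2m}$, $C'_l$ and
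the meridians of the four arcs of $U\setminus(B\cup B')$. These six curves form a pants
decomposition of the genus three surface $\partial E$. So Theorem \ref{thm:myers}(b) applies.
\item A piece between consecutive level spheres is the exterior of the planar tetrahedral graph in
$S^3$, with the six meridians removed. It is hyperbolic with totally geodesic boundary, being a
union of two regular ideal octahedra; see \cite{CT}.
\item In each of the two innermost balls, $\gamma$ is an equator and both cups run from one
hemisphere to the other. So this piece is the product of a thrice-punctured sphere with an
interval.
\end{enumerate}
Hence $Y\setminus\mathcal L$ is obtained by gluing the pieces (i) and (ii) along totally geodesic
thrice-punctured spheres. Every homeomorphism between such surfaces is isotopic to an isometry;
compare \cite{Adams}. Choose cross-sections of the annular cusps whose core curves all have the
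same small length. They fit together into Euclidean tori, so the glued metric is complete and has
finite volume.
\end{proof}

\subsection{The knots}
In the free group on $x,y$, define $w_1=x$ and $w_{i+1}=[w_i,y]$. Fix $k\geq2$. The element $w_k$
is a non-trivial commutator, so it is not a power of $x$. After conjugating it by a suitable power
of $x$, we get a reduced word
\begin{equation}\label{eq:word}
w=x^{e_l}\,y^{e_{l-1}}\cdots y^{e_2}\,x^{e_1},\qquad\text{with all } e_i\neq0 .
\end{equation}

\begin{definition}\label{def:knot}
Let $m,n\geq1$, and let $\mathcal L$ be the link of Proposition \ref{prop:link}, with $l$ as in
\eqref{eq:word}. Twist $U$ by $n$ full twists along each $C_i$, and by $ne_i$ full twists along
each $C'_i$. Then discard the circles $C'_i$ and perform $3$-surgery on each $C_i$. We call the
resulting framed knot $K=K(k,m,n)$.
\end{definition}

The circles $C_i$ form an unlink in $B$. Thus $K$ lies in $X=Y\#(\#^{2m}L)$.

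\begin{cor}\label{cor:hyp}
Fix $k$ and $m$. For all large $n$, the knot $K(k,m,n)$ is hyperbolic. For such $n$, all but
finitely many of the manifolds $X_K(p)$ are hyperbolic with first Betti number $b_1(Y)$. Any
infinite set of integers $p$ gives infinitely many distinct manifolds.
\end{cor}

\begin{proof}
Undo the twists by Rolfsen moves \cite[Chapter 9]{Rolfsen}. This exhibits the exterior of $K$ as
the Dehn filling of the exterior of $\mathcal L$ along the slopes $3/(1\pm3n)$ on the $C_i$ and
$\pm1/(ne_i)$ on the $C'_i$. These slopes leave every finite set as $n\to\infty$. By Thurston's
Dehn surgery theorem \cite{Thurston}, $K$ is hyperbolic for large $n$. By the same theorem,
$X_K(p)$ is hyperbolic for large $|p|$, and its volume approaches that of $X\setminus K$ strictly
from below. This also gives the last claim.

Twisting inside $B'$ does not change the homotopy class of a knot. So $K$ is homotopic into the
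summand $\#^{2m}L$, and it is rationally null-homologous. Hence $b_1(X_K(p))=b_1(X)=b_1(Y)$ for
all but at most one $p$.
\end{proof}

\section{Transfer of growth}\label{sec:transfer}

In this section we estimate $Z_r(X,K;a)$, uniformly in the color $a$.

We use the fact that our category is unitary \cite{Wenzl,Turaev}. Morphisms have an operator norm,
which is submultiplicative under composition and tensor product. Braidings and twists are unitary,
and a cup or cap of color $a$ has norm $\sqrt{d_a}$.

\subsection{Operators on four strands}
A tangle in $B$ that agrees with $\beta$ near $\partial B$ and is colored by $a$ evaluates to a
vector in the Hilbert space
\[
W_a=\Hom\big(V_0,\ V_a\otimes V_a^*\otimes V_a\otimes V_a^*\big).
\]
Let $\xi\in W_a$ be the vector of $\beta$. Let $\mathrm{cap}\colon W_a\to\C$ be the functional
given by the two caps. Then
\begin{equation}\label{eq:cap}
\|\xi\|=\|\mathrm{cap}\|=d_a,\qquad \mathrm{cap}(\xi)=\langle U\rangle=d_a .
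\end{equation}
Fusing the two strands enclosed by $\gamma$ gives an orthonormal basis $\{e^\gamma_b\}$ of $W_a$,
indexed by $b=0,2,\dots,2\tilde a$. Fusing the strands enclosed by $\delta$ gives another one,
$\{e^\delta_b\}$. The full twists $T_\gamma$ and $T_\delta$ are diagonal in these respective
bases, with eigenvalues $\theta_b$.

A $3$-framed surgery circle around a band of color $b$ contributes to \eqref{eq:RT} the factor
\[
\kappa^{-1}\frac{g_3(b)}{S_{0b}}=\Lambda\,\omega_b,\qquad
\Lambda:=\kappa^{-1}\D\,g_3(0),\qquad
\omega_b:=\frac{g_3(b)}{d_b\,g_3(0)} .
\]
By Lemma \ref{lem:gauss}(b), for large $r$ we have
\begin{equation}\label{eq:omega}
|\Lambda|\asymp r,\qquad \omega_0=1,\qquad |\omega_b|\leq\frac{6}{5d_b}.
\end{equation}
Define operators on $W_a$ by
\[
O_\gamma e_b^\gamma=\omega_b\theta_b^n\,e_b^\gamma,\qquad
O_\delta e_b^\delta=\omega_b\theta_b^n\,e_b^\delta,\qquad
R_a=O_\delta O_\gamma .
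\]
Then two consecutive circles $C_{2i-1},C_{2i}$, together with their twists, act by
$\Lambda^2R_a$. The next lemma is the source of the damping.

\begin{lem}\label{lem:damp}
There are absolute constants $\varepsilon>0$ and $r_0$ such that
$\|R_a\|\leq d_a^{-\varepsilon}$ for all $r\geq r_0$, all $n$ and all colors $a$. Moreover,
$R_0$ and $R_{r-2}$ are identity operators.
\end{lem}

\begin{proof}
If $\tilde a=0$, then only $b=0$ occurs, so $R_a=1$ and $d_a=1$. Assume that $\tilde a\geq1$.

We first claim that
\begin{equation}\label{eq:sixj}
|\langle e_b^\gamma,e_{b'}^\delta\rangle|\leq\frac{\sqrt{d_bd_{b'}}}{d_a}.
\end{equation}
Normalize trivalent vertices to be unit vectors. Then a tree with four leaves whose inner edge has
color $c$ is a vector of norm $d_c^{-1/2}$. So the left side of \eqref{eq:sixj} equals
$\sqrt{d_bd_{b'}}\,|\tau|$, where $\tau$ is the value of a planar tetrahedral graph with two
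opposite edges colored $b,b'$ and the other four colored $a$. The same graph can be split into two
such trees whose inner edges are opposite edges of color $a$. The Cauchy--Schwarz inequality gives
$|\tau|\leq 1/d_a$, which proves the claim.

Now bound $\|R_a\|$ by its Hilbert--Schmidt norm. By \eqref{eq:sixj} and \eqref{eq:omega},
\begin{equation}\label{eq:HS}
\|R_a\|\ \leq\ \frac1{d_a}\sum_b d_b|\omega_b|^2\ \leq\
\frac1{d_a}\Big(1+\frac{36}{25}\sum_{i=1}^{\tilde a}\frac1{d_{2i}}\Big).
\end{equation}
As $b$ runs over the colors, $\tilde b+1$ takes each value at most twice. By \eqref{eq:dim}, the
last sum is therefore at most $\pi(1+\log\tilde a)$. Hence there is an absolute constant $A\geq2$
such that
\[
\|R_a\|\leq(\tilde a+1)^{-1/2}\leq d_a^{-1/2}\qquad\text{whenever }\tilde a\geq A .
\]
For each of the finitely many values $1\leq\tilde a<A$, the right side of \eqref{eq:HS} converges
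as $r\to\infty$ to
\[
\frac1{\tilde a+1}\Big(1+\frac{36}{25}\sum_{i=1}^{\tilde a}\frac1{2i+1}\Big)
\ \leq\ \frac{1+\frac{12}{25}\tilde a}{1+\tilde a}\ \leq\ \frac{37}{50}.
\]
So for these colors $\|R_a\|\leq3/4$ when $r$ is large, while $d_a\leq A$. It suffices to choose
$\varepsilon\leq1/2$ with $A^{-\varepsilon}\geq3/4$.
\end{proof}

The twists inside $B'$ act on $W_a$ by the unitary operator $Q_a:=w(T_\gamma^n,T_\delta^n)$, where
$w$ is the word \eqref{eq:word}.

\begin{lem}\label{lem:comm}
For all $r$ and $a$, we have $\|Q_a-1\|\leq(32\,n\,d_a^2/r)^k$.
\end{lem}

\begin{proof}
For $b\leq2\tilde a$, inequality \eqref{eq:dim} gives
\[
|\theta_b-1|\leq \frac{2\pi\,\tilde a(\tilde a+1)}r\leq \frac{16\,d_a^2}r .
\]
So $T_\gamma^n$ and $T_\delta^n$ lie within $16\,n\,d_a^2/r$ of the identity. Unitary operators
$F,G$ satisfy
\[
\|[F,G]-1\|=\|FG-GF\|\leq2\,\|F-1\|\,\|G-1\|,
\]
and unitary conjugation preserves the distance to the identity. The lemma follows by induction
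on $k$.
\end{proof}

Replace the balls $B$ and $B'$ by coupons labeled $f,f'\in W_a$, and keep the four arcs of $U$
outside them. This gives a ribbon graph in $Y$. Its invariant is a bilinear form $\Omega_a(f,f')$.

\begin{lem}\label{lem:outside}
\leavevmode
\begin{enumerate}[(a)]
\item We have $\Omega_a(f,\xi)=Z_r(Y)\,\mathrm{cap}(f)$.
\item There is an integer $h$, depending only on $Y$ and $B'$, such that
$|\Omega_a(f,f')|\leq r^h\|f\|\,\|f'\|$ for all $r$ and $a$.
\end{enumerate}
\end{lem}

\begin{proof}
Putting $\xi$ in $B'$ restores the two caps of $U$. The graph is then isotopic into a collar
neighborhood of $B$, which proves (a).

For (b), fix a diagram of the graph together with a surgery link for $Y$, and apply
\eqref{eq:RT}. Each coloring gives a composition of the two coupons with a fixed number of
crossings, twists, cups and caps. Each of the latter has norm at most $r$. Each surgery component
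has fewer than $r$ colors, and the coefficients in \eqref{eq:RT} have modulus at most one.
\end{proof}

\subsection{The colored invariants of $K$}

\begin{prop}\label{prop:colored}
Let $K=K(k,m,n)$. For all $r\geq r_0$ and all colors $a$,
\[
Z_r(X,K;a)=\Lambda^{2m}\big(c_a\,Z_r(Y)+\eta_a\big),
\]
where $c_0=c_{r-2}=1$ and
\[
|c_a|\leq d_a^{\,2-\varepsilon m},\qquad
|\eta_a|\leq(32n)^k\,r^{h-k}\,d_a^{\,2k+2-\varepsilon m}.
\]
\end{prop}

\begin{proof}
The circles $C_i$ are split from each other and from a surgery link for $Y$. So each of them adds
$1$ to the signature in \eqref{eq:RT}, and this is already accounted for in $\Lambda$. The
contents of $B$ evaluate to $\Lambda^{2m}R_a^m\xi$, and the contents of $B'$ evaluate to $Q_a\xi$.
Thus
\[
Z_r(X,K;a)=\Lambda^{2m}\,\Omega_a(R_a^m\xi,\,Q_a\xi).
\]
By Lemma \ref{lem:outside}(a), the stated formula holds with
\[
c_a=\mathrm{cap}(R_a^m\xi),\qquad \eta_a=\Omega_a\big(R_a^m\xi,\,(Q_a-1)\xi\big).
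\]
The values of $c_0$ and $c_{r-2}$ and both bounds follow from \eqref{eq:cap} and Lemmas
\ref{lem:damp}, \ref{lem:comm} and \ref{lem:outside}(b).
\end{proof}

We can now prove the transfer theorem.

\begin{thmB}
Let $Y$ be a closed, connected, oriented $3$-manifold and let $N\geq1$. There are an integer
$m\geq1$ and a hyperbolic knot $K$ in $X=Y\#(\#^{2m}L)$ with infinitely many distinct integral
surgeries $M$ satisfying the following:
\begin{enumerate}[(a)]
\item The manifold $M$ is hyperbolic and $b_1(M)=b_1(Y)$.
\item We have $Z_r(M)=\Phi_r\cdot\big(Z_r(Y)+O(r^{-N})\big)$, where $|\Phi_r|\asymp r^{2m-3/2}$.
\end{enumerate}
\end{thmB}

\begin{proof}
The order of the choices matters. The integer $h\geq 0$ of Lemma \ref{lem:outside} is fixed first,
and we set $k=h+N+1$. Next we choose $m$ so large that
\begin{equation}\label{eq:m}
\varepsilon m\geq2k+3\qquad\text{and}\qquad
2\sum_{i\geq2}\Big(\frac{2i}{\pi}\Big)^{3-\varepsilon m}\leq1 .
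\end{equation}
This is possible because $4/\pi>1$ and $\varepsilon$ does not depend on $n$. Then we choose $n$ as
in Corollary \ref{cor:hyp} and put $K=K(k,m,n)$. Finally, let $M=X_K(p)$, where $p$ is a large
multiple of $4$. By Corollary \ref{cor:hyp}, we obtain infinitely many distinct manifolds
satisfying (a).

By \eqref{eq:surgery} and Proposition \ref{prop:colored},
\[
Z_r(M)=\kappa^{-\sigma}\D^{-1}\Lambda^{2m}\Big(F_r\,Z_r(Y)+\sum_ad_a\theta_a^p\eta_a\Big),
\qquad F_r:=\sum_ad_a\theta_a^pc_a .
\]
We have $\theta_0=1$ and $\theta_{r-2}=i^{\,r-2}$. Since $4$ divides $p$, the colors $0$ and $r-2$
each contribute $1$ to $F_r$. By \eqref{eq:dim} and \eqref{eq:m}, the other colors contribute at
most $1$ in total. Hence $1\leq|F_r|\leq3$.

Since $d_a\geq1$ and $\varepsilon m\geq 2k+3$, we also have
\[
\Big|\sum_ad_a\theta_a^p\eta_a\Big|\leq r\cdot(32n)^k\,r^{h-k}=O(r^{-N}).
\]
So (b) holds with $\Phi_r=\kappa^{-\sigma}\D^{-1}\Lambda^{2m}F_r$. Indeed,
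$\D\asymp r^{3/2}$ and $|\Lambda|\asymp r$, so that $|\Phi_r|\asymp r^{2m-3/2}$.
\end{proof}

\begin{remark}
Note that $\Lambda=\D Z_r(L)$, and so $Z_r(X)=\Lambda^{2m}Z_r(Y)$. If $|Z_r(Y)|\geq r^{-N}$ for
large $r$, then Proposition \ref{prop:colored} and \eqref{eq:m} give
\[
\sum_a|Z_r(X,K;a)|^2\asymp|Z_r(X)|^2 .
\]
That is, the hyperbolic manifold $X\setminus K$ and its reducible filling $X$ have comparable
Turaev--Viro invariants. This is the sense in which the filling inequality is an equality for our
knots.
\end{remark}

\section{An application to the asymptotic expansion conjecture}\label{sec:AEC}

We first isolate a consequence of Conjecture \ref{conj:AEC} that involves only absolute values.

\begin{lem}\label{lem:power}
Suppose that $Z_r(M)$ has an expansion as in Conjecture \ref{conj:AEC}, with any distinct phases
$s_1,\dots,s_t\in\R/\Z$ and any real exponents. Then either $Z_r(M)=O(r^{-N})$ for every $N$, or
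there is $d'\in\R$ such that
\[
0<\limsup_{r\to\infty}\ r^{-d'}|Z_r(M)|<\infty .
\]
\end{lem}

\begin{proof}
If all the series $P_\nu$ vanish, we are in the first case. Otherwise let $d'$ be the largest
exponent that occurs. Then
\[
r^{-d'}Z_r(M)=\sum_\nu b_\nu e^{2\pi irs_\nu}+o(1),
\]
with the $b_\nu$ not all zero. The sum is bounded. Its mean square over $r$ equals
$\sum_\nu|b_\nu|^2>0$, so it does not tend to zero.
\end{proof}

A sequence of order $r^d(\log r)^j$ with $j\geq1$ satisfies neither alternative. In particular,
Theorem \ref{thm:flat} shows that Conjecture \ref{conj:AEC} fails for $Y_0$. A change of framing
multiplies $Z_r$ by a number of modulus one, so it does not affect this conclusion.

\begin{thmC}
For every $j\geq1$ there are an integer $d$ and infinitely many closed hyperbolic rational
homology spheres $M$ such that:
\begin{enumerate}[(a)]
\item We have $|Z_r(M)|\asymp r^{d}(\log r)^j$.
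\item Conjecture \ref{conj:AEC} fails for $M$.
\end{enumerate}
\end{thmC}

\begin{proof}
Let $Y$ be the connected sum of $j$ copies of $Y_0$. It is a rational homology sphere. By
\eqref{eq:sum} and Theorem \ref{thm:flat},
\[
|Z_r(Y)|=\D^{j-1}|Z_r(Y_0)|^j\asymp r^{2j-3/2}(\log r)^j .
\]
Theorem \ref{thm:transfer}, applied with $N=1$, gives infinitely many hyperbolic rational homology
spheres satisfying (a) with $d=2m+2j-3$. Part (b) follows from Lemma \ref{lem:power}.
\end{proof}

All of our examples have torsion in their first homology. We do not know the answers to the
following questions.

\begin{ques}
Does Conjecture \ref{conj:AEC} fail for some hyperbolic integral homology sphere?
\end{ques}

\begin{ques}
Does every closed oriented $3$-manifold satisfy Conjecture \ref{conj:AEC} once the coefficients of
the series $P_\nu$ are allowed to be polynomials in $\log r$?
\end{ques}

\end{document}
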